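\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\one{\mathbf 1}
\def\Ent{\mathrm{Ent}}
\def\tmix{\tau_{\mathrm{mix}}}
\def\trw{\tau_{\mathrm{mix}}^{\mathrm{RW}}}

\begin{document}

\title[The constrained Ising process on transitive graphs]{Mixing times for the constrained Ising process on all transitive graphs, from low to constant density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the kinetically constrained Ising process (KCIP, or FA-1f model), a vertex resamples its state from the Bernoulli$(p)$ law whenever it has an occupied neighbour. We determine the mixing time of this process, up to logarithmic factors, on every vertex-transitive graph of bounded degree and at every density $1/n\le p\le1/2$. For a graph with $n$ vertices and diameter $D$, the answer is $p^{-2}+Dp^{-3/2}+D^2/(np^2)$. The upper bound follows from a corrected form of a conjecture of Aldous, which we prove on arbitrary graphs. It also gives polylogarithmic mixing on every expander at fixed density. Transitivity cannot be dropped from the formula: on the binary tree at small fixed density, the mixing time is at least $\exp(c\sqrt{\log n})$.
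\end{abstract}

\maketitle

\section{Introduction}

The kinetically constrained Ising process (KCIP) is the simplest of the models of glassy dynamics proposed by Fredrickson and Andersen \cite{FA}. Let $G=(V,E)$ be a connected graph with $n\ge3$ vertices, maximum degree $\Delta$ and diameter $D$. A configuration is a set $\eta\subset V$ of occupied vertices, or particles. Put $c_x(\eta)=1$ if $x$ has a neighbour in $\eta$, and $c_x(\eta)=0$ otherwise. The KCIP $(\eta_t)_{t\ge0}$ with density $p$ has generator
\[
\cL f(\eta)=\sum_{x\in V}c_x(\eta)\big[pf(\eta\cup x)+(1-p)f(\eta\setminus x)-f(\eta)\big].
\]
It is reversible for the product Bernoulli$(p)$ measure $\mu$. On nonempty configurations it is irreducible, with stationary law $\pi=\mu(\,\cdot\mid\eta\ne\emptyset)$. Its mixing time is
\[
\tmix=\inf\Big\{t:\ \max_{\eta\neq\emptyset}\|\P_\eta(\eta_t\in\cdot)-\pi\|_{\mathrm{TV}}\le\tfrac14\Big\}.
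\]
One unit of time corresponds to $n$ steps of the discrete chain studied in \cite{PS17}.

Aldous proposed the KCIP as a way to store data in a network, and asked how $\tmix$ depends on the graph. Let $\trw$ be the mixing time of the lazy random walk on $G$. For bounded degree, and in our time scale, his prediction \cite[Conjecture 1]{PS17} is the following.

\begin{conj}[Aldous]
$\tmix=O(p^{-1}\trw)$.
\end{conj}

Pillai and Smith \cite{PS17} disproved this on the torus $\mathbb Z_L^d$, $d\ge3$, at density $p=c/n$, where they found $\tmix$ up to a logarithmic factor. They left open the treatment of other graphs and of other densities. Our main result covers all transitive graphs, and all densities from that regime up to $1/2$.

\begin{thm}[Mixing on transitive graphs]\label{ThmTrans}
Let $G$ be vertex-transitive, let $1/n\le p\le1/2$, and set
\[
T=\frac1{p^2}+\frac{D}{p^{3/2}}+\frac{D^2}{np^2}.
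\]
There are absolute constants $c,C>0$ such that
\[
\frac{c\,T}{\Delta^3\log^2n}\ \le\ \tmix\ \le\ C\Delta^{10}\,T\log^5n .
\]
The lower bound holds without transitivity.
\end{thm}

\begin{remark}
On transitive graphs of bounded degree, $\trw$ equals $D^2$ up to logarithmic factors. Ignoring such factors, Aldous' bound therefore holds on these graphs exactly when $p\gtrsim D^{-2}$. In the same sense, the modified bound $p^{-1}\trw+p^{-2}$ discussed in \cite[Section 9]{PS17} always holds on them. It can be far from sharp: at fixed density the mixing time is about $D$, not $D^2$.
\end{remark}

The upper bound comes from a result for arbitrary graphs. Let $Lg(x)=\sum_{y\sim x}(g(x)-g(y))$ be the Laplacian and $\gamma$ its smallest positive eigenvalue. Let $h=\min_{0<|S|\le n/2}|\partial S|/|S|$, where $\partial S$ is the edge boundary. For $s>0$ put $Q_s=(I+sL)^{-1}$. This is the transition matrix of the random walk with generator $-L$, run for an exponential time of mean $s$. Define
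\begin{equation}\label{EqDefS}
K=1000\Delta^2\log n,\qquad s_*=\min\Big\{s\ge1:\ \max_xQ_s(x,x)\le\frac1n+\frac p{3K}\Big\}.
\end{equation}
Roughly, $s_*$ is the time the walk needs to spread over $K/p$ vertices.

\begin{thm}[Mixing on general graphs]\label{ThmGen}
For every connected graph $G$ and every $1/n\le p\le1/2$,
\[
\tmix\le\frac{C\Delta^6\log^3n}{p}\Big(s_*+\min\Big\{\frac1\gamma,\frac{\sqrt{s_*}}h\Big\}\Big).
\]
\end{thm}

Since $1/\gamma=O(\trw)$, Aldous' bound becomes true on every bounded-degree graph, up to a factor $\log^3n$, once $s_*$ is added to $\trw$. The term $\sqrt{s_*}/h$ captures the faster, ballistic spreading that occurs at higher density.

\begin{cor}\label{CorExp}
Consider graphs of bounded degree.
\begin{enumerate}
\item For each fixed $p\in(0,1/2]$, we have $\tmix=O(h^{-1}\log^5n)$.
\item On any family of expanders, $cp^{-2}\le\tmix\le Cp^{-2}\log^4n$ for all $1/n\le p\le1/2$, with $c,C$ depending only on the family.
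\end{enumerate}
\end{cor}

At fixed density the relaxation time is bounded uniformly over graphs \cite[Theorem 6.4]{CMRT}. One might then expect the mixing time to be close to the diameter on every bounded-degree graph. This is false.

\begin{thm}[Slow mixing on trees]\label{ThmTree}
There is $c>0$ such that, on the complete binary tree with $n$ vertices, $\tmix\ge\exp(c\sqrt{\log n})$ for all large $n$ and all $1/n\le p\le1/500$.
\end{thm}

From now on $1/n\le p\le1/2$ and $\ell=\log n$, and $c,C$ are positive absolute constants that may change between lines. We assume that $n$ exceeds a large absolute constant, which only affects $c$ and $C$. The Dirichlet form of the KCIP is
\[
\cE(f)=p\sum_\eta\mu(\eta)\sum_{y\notin\eta}c_y(\eta)\big(f(\eta\cup y)-f(\eta)\big)^2 .
\]
We also write $\cE_G(g)=\sum_{xy\in E}(g(x)-g(y))^2$ and $\Ent(F)=\mu\big(F\log(F/\mu(F))\big)$. Norms and inner products of functions on $V$ use counting measure.

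\subsection{Relation to earlier work}
For $p=c/n$, the torus was treated in \cite{PS17,PS19}, and Shapira \cite{Sh} proved a further lower bound in dimension two. Hartarsky, Martinelli and Toninelli \cite{HMT} bounded the log-Sobolev constant on general graphs by comparison with a branching and coalescing exclusion process. Theirs is the closest work to ours, and Lemma \ref{LemComp} follows their argument. Their mixing bounds are nearly sharp at $p=c/n$ on many graphs. On bounded-degree graphs, however, they are never smaller than $n/p$.

At constant density, results out of equilibrium have required $p$ to be large. See \cite{BCMRT} for graphs of polynomial growth, \cite{Er} for cutoff on an interval, \cite{HT} for boxes in $\mathbb Z^d$ and \cite{DG} for nonamenable graphs. The recent papers \cite{Ch,GM} concern oriented constraints and dynamics with added noise. The survey \cite{MST} lists linear mixing on boxes at every density as a conjecture. Corollary \ref{CorExp}(1) proves it up to a polylogarithmic factor for all $p\le1/2$. At small fixed density, the best bound we know of in the literature for boxes or expanders is $O(n)$, which follows from the spectral gap.

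The scale $\exp(\sqrt{\log n})$ also appears in the cover time of the frog model on trees \cite{He,HJJ}. Local extinction on infinite trees, which drives Theorem \ref{ThmTree}, is known for the related Williams--Bjerknes model \cite{LTV}. Other borrowed tools are credited where they are used.

\subsection{Outline of the paper}
Section \ref{SecRoad} explains the time scales and the strategy. Section \ref{SecGeneral} reduces the upper bound to a family of log-Sobolev inequalities. Section \ref{SecLower} contains the lower bounds. Sections \ref{SecWalk} and \ref{SecLSI} prove the log-Sobolev inequalities, and Section \ref{SecProof} completes the upper bounds. Section \ref{SecConc} lists open questions.

\section{A roadmap for the proofs}\label{SecRoad}

\subsection{Heuristics and time scales}
An isolated particle moves by creating a neighbour and then dying, so it walks at rate about $p$. The three terms of $T$ arise as follows.
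\begin{enumerate}
\item For a particle to split in two, three particles must be present at once. This takes time $p^{-2}$.
\item A population that diffuses at rate $p$ and branches at rate $p^2$ has a front of speed $\sqrt{p\cdot p^2}$. Crossing the graph takes time $Dp^{-3/2}$.
\item On a thin graph, of cross-section $n/D$, the front is slower. Moving a particle at speed $v$ costs entropy $v^2/p$ per unit time, while filling the graph at that speed releases only $vpn/D$. Thus $v\lesssim p^2n/D$.
\end{enumerate}

There are two obstacles to an upper bound. The KCIP is not monotone, since extra particles can destroy existing ones. Moreover, at small $p$ a population need not persist where it was created: on the infinite regular tree it drifts to infinity. Block constructions are therefore unsuited to graphs that are locally tree-like, and we use a global functional inequality.

\subsection{Sketch of the argument}
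The log-Sobolev constant of the KCIP is poor because of configurations with few particles. We show that the inequality improves in proportion to the number of particles.
\begin{itemize}
\item[\textbf{Step 1.}] A log-Sobolev inequality with constant $T_0np/k$ on $\{|\eta|\ge k\}$, for every $k$, gives $\tmix\le CT_0\ell^2$ (Lemma \ref{LemMix}).
\item[\textbf{Step 2.}] Let $u_\eta(y)$ be the probability that the walk from $y$ hits $\eta$ within time about $s_*$. The KCIP dominates, in Dirichlet form, a process that refreshes each $y$ at rate about $pu_\eta(y)/s_*$ (Lemma \ref{LemComp}).
\item[\textbf{Step 3.}] Split $V$ into two interlaced halves. If a law has small Dirichlet form, the particles in one half force the other half to contain a Bernoulli sample of the region they cover. That sample covers a strictly larger region. The same holds with the halves exchanged, so the region is almost empty or almost everything (Lemma \ref{LemHalves}).
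\item[\textbf{Step 4.}] Having $k$ particles excludes the first case. In the second, the constraint is harmless and the log-Sobolev inequality for $\mu$ applies (Proposition \ref{PropLSI}).
\end{itemize}

\section{A general mixing bound}\label{SecGeneral}

We truncate densities as in the spectral profile method \cite{GMT}. The additional point is that a bound on the density keeps the process away from configurations with few particles.

\begin{lemma}[Mixing from log-Sobolev inequalities]\label{LemMix}
Let $np\ge100\ell$. Suppose that for every real $k\in[1,np]$ and every $f\ge0$ with $\mu(f^2)=1$, the measure $\nu=f^2\mu$ satisfies
\begin{equation}\label{EqLSI}
\Ent(f^2)\le\frac{np}k\,T_0\,\cE(f)+n^2\nu(|\eta|<k)+n^{-2}.
\end{equation}
Then $\tmix\le CT_0\ell^2$.
\end{lemma}

\begin{proof}
Let $z=-\log\mu(\emptyset)\in[np,2np]$. Since $1/n\le p/(1-p)\le1$,
\begin{equation}\label{EqMass}
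\mu(\eta)\ge e^{-z-|\eta|\ell},\qquad\mu(|\eta|<k)\le e^{-z+2k\ell}.
\end{equation}
Fix a nonempty initial state. Let $f_t$ be the density of $\eta_t$ with respect to $\mu$, and put $F_t(a)=\mu((f_t-e^a)_+)$. Then $F_0(z+n\ell)=0$.

Let $a>b\ge1/40$ and $k\in[1,np]$ satisfy one of
\[
\text{(i) }k=1,\qquad\text{(ii) }b\ge z+k\ell,\qquad\text{(iii) }2a-b+2k\ell+6\ell\le z.
\]
We claim that
\begin{equation}\label{EqStep}
F_{t+r}(b)\le F_t(a)+\frac1n\qquad\text{for }r=T_0\frac{np}{kb}(a-b+2\ell).
\end{equation}
Set $g_\theta=e^{\theta\cL}\min(f_t,e^a)$ and $H_\theta=(g_\theta-e^b)_+$. Then $F_{t+r}(b)\le F_t(a)+\mu(H_r)$, and $\mu(H_\theta)$ is nonincreasing. Suppose that $\mu(H_r)>1/n$. The support of $H_\theta$ has measure at most $e^{-b}$, so Cauchy--Schwarz gives
\begin{equation}\label{EqContra}
\mu(H_\theta^2)>e^bn^{-2}\qquad(0\le\theta\le r).
\end{equation}

Apply \eqref{EqLSI} to $f=H_\theta/\mu(H_\theta^2)^{1/2}$. The bound on the support gives $\Ent(f^2)\ge b$. In case (i), $\nu(|\eta|<k)=0$. The same holds in case (ii), by \eqref{EqMass}, since each $\eta$ in the support has $\mu(\eta)\le e^{-b}$. In case (iii), \eqref{EqMass}, \eqref{EqContra} and $H_\theta\le e^a$ give $\nu(|\eta|<k)\le n^{-4}$. In all cases the last two terms of \eqref{EqLSI} total at most $b/2$, so
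\[
\frac d{d\theta}\mu(H_\theta^2)=2\mu(H_\theta\cL g_\theta)\le-2\cE(H_\theta)\le-\frac{kb}{npT_0}\mu(H_\theta^2).
\]
As $\mu(H_0^2)\le e^a$, this contradicts \eqref{EqContra} at $\theta=r$. This proves \eqref{EqStep}.

Starting from $a=z+n\ell$, apply \eqref{EqStep} repeatedly until $a\le1/20$, as follows.
\begin{itemize}
\item If $a\ge z+40\ell$, take $b=(a+z)/2$ and $k=\min\{np,(b-z)/\ell\}$. Then (ii) holds and $r\le2T_0\ell$.
\item If $|a-z|<40\ell$, take $b=z-40\ell\ge np/2$ and $k=1$. Then $r\le CT_0\ell$.
\item If $a\le z-40\ell$, put $m=\min\{a,z-a\}$, and take $b=a-m/4$ and $k=(z-a)/(4\ell)$. Then (iii) holds and $np/(kb)\le11\ell/m$, so $r\le CT_0\ell(1+\ell/a)$.
\end{itemize}
There are at most $C\ell$ steps. Once $a\le z/2$, the levels decrease geometrically, so the total time is $t\le CT_0\ell^2$. At that time the total variation distance from $\mu$ is $F_t(0)\le e^{1/20}-1+C\ell/n$. Finally, $\|\mu-\pi\|_{\mathrm{TV}}=e^{-z}\le1/n$.
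\end{proof}

\section{Lower bounds for the mixing time}\label{SecLower}

The worst-case distance from $\pi$ at time $j\tmix$ is at most $2^{-j}$ \cite[Section 4.5]{LP}. Hence a distance of at least $c$ at time $t$ implies $\tmix\ge c't$.

\subsection{A corrected particle count}
We use a simplified, weighted version of the corrected number of components from \cite{PS17}. Let $I(\eta)$ be the set of particles with no occupied neighbour. For $w:V\to[0,\infty)$ and $0<\alpha\le1/2$, put $\bar w(x)=\sum_{y\sim x}w(y)$ and
\[
\Phi_w(\eta)=\sum_{x\in I(\eta)}w(x)+\big(\tfrac12+\alpha\big)\sum_{x\in\eta\setminus I(\eta)}w(x).
\]

\begin{lemma}[Drift of the corrected count]\label{LemDrift}
For every $\eta$,
\[
\cL\Phi_w(\eta)\le p\sum_{x\in I(\eta)}\Big[\big(\tfrac12+\alpha\big)\bar w(x)-\big(\tfrac12-\alpha\big)\deg(x)w(x)\Big]+\sum_{x\in\eta\setminus I(\eta)}\big[p\bar w(x)-\alpha w(x)\big].
\]
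\end{lemma}

\begin{proof}
A birth at $y$ adds $(\frac12+\alpha)w(y)$ and subtracts $(\frac12-\alpha)w(x)$ for each isolated particle $x\sim y$. The possible birth sites have total weight at most $\sum_{x\in\eta}\bar w(x)$, and they include all neighbours of isolated particles. A non-isolated particle $x$ dies at rate $1-p$ and becomes isolated at rate at most $1-p$. These two events contribute at most $-2\alpha(1-p)w(x)\le-\alpha w(x)$.
\end{proof}

\subsection{The lower bound in Theorem \ref{ThmTrans}}
Take $\alpha=\min\{4\Delta p,1/2\}$. If $\bar w\le(\deg+p)w$, then Lemma \ref{LemDrift} gives
\begin{equation}\label{EqGrowth}
\cL\Phi_w\le16\Delta^2p^2\Phi_w .
\end{equation}
Indeed, an isolated particle contributes at most $p(2\alpha\Delta+p)w(x)$. Any other contributes at most $(2\Delta p-\alpha)w(x)$, which is nonpositive unless $\alpha=1/2$, in which case $8\Delta p\ge1$.

Choose an endpoint $x_0$ of a diameter for which $S=\{y:d(x_0,y)\ge D/2\}$ has at least $n/2$ elements. Then $\pi(\eta\cap S\ne\emptyset)\ge1/3$. Start the process from $\{x_0\}$.

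\emph{First term.} For $w\equiv1$ we have $\Phi_w\ge1$ on nonempty sets, and $\Phi_w\ge3/2$ when $|\eta|\ge3$. So \eqref{EqGrowth} gives $\P(|\eta_t|\ge3)\le2(e^{16\Delta^2p^2t}-1)$. Since $\pi(|\eta|\ge3)\ge c$,
\begin{equation}\label{EqLB1}
\tmix\ge c\Delta^{-2}p^{-2}.
\end{equation}

\emph{Second term.} Let $w=Q_{1/p}\one_S$. Then $\bar w\le(\deg+p)w$, and $w\ge p/(p+\Delta)\ge n^{-2}$ on $S$. Put $a=\frac12\sqrt{p/\Delta}$ and $g=e^{ad(\cdot,S)}w$. Pairing the equation $(I+L/p)w=\one_S$ with $e^{2ad(\cdot,S)}w$ gives
\[
\langle g,\one_S\rangle\ge\|g\|_2^2-\frac{2\cosh a-2}p\sum_{xy\in E}g(x)g(y)\ge\frac12\|g\|_2^2 .
\]
Hence $w(x_0)\le2\sqrt n\,e^{-aD/2}$, and by \eqref{EqGrowth}
\[
\P(\eta_t\cap S\ne\emptyset)\le4n^{5/2}\exp(16\Delta^2p^2t-aD/2).
\]
If $aD\ge40\ell$, this is below $1/6$ at $t=aD/(64\Delta^2p^2)$. Otherwise $Dp^{-3/2}\le80\sqrt\Delta\,\ell p^{-2}$ and \eqref{EqLB1} applies. In both cases
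\begin{equation}\label{EqLB2}
\tmix\ge cDp^{-3/2}/(\Delta^3\ell).
\end{equation}

\emph{Third term.} We apply Davies' method \cite{Da} on configuration space. Let $Z(\eta)=\sum_{y\in\eta}e^{-d(y,S)}$ and $g_t=Z^af_t$, where $f_t$ is the density of $\eta_t$ with respect to $\mu$ and now $0<a\le1/4$. For $y\notin\eta$ with $c_y(\eta)=1$, put $r_y=\log(Z(\eta\cup y)/Z(\eta))$. Then $r_y\le e$ and $\sum_yr_y\le e\Delta$. So $\beta_y=2\cosh(ar_y)-2$ satisfies $\beta_y\le1$ and $\sum_y\beta_y\le16\Delta a^2$. Writing $g=g_t(\eta)$ and $g'=g_t(\eta\cup y)$,
\[
\frac12\frac d{dt}\mu(g_t^2)=p\sum_\eta\mu(\eta)\sum_{y\notin\eta}c_y(\eta)\big[\beta_ygg'-(g'-g)^2\big]\le32\Delta pa^2\mu(g_t^2),
\]
because the bracket is at most $2\beta_yg^2$. Put $m=2np\ell$, so that $\mu(\{x_0\})^{-1/2}\le e^m$. Since $Z\ge1$ on sets that meet $S$,
\[
\P(\eta_t\cap S\ne\emptyset)\le\mu(g_t^2)^{1/2}\le\exp(32\Delta pa^2t-aD/2+m).
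\]
If $D\ge32m$, take $a=8m/D$ and $t=D/(128\Delta pa)$. The right side is then $e^{-m}<1/6$, so $\tmix\ge cD^2/(\Delta np^2\ell)$. Otherwise $D^2/(np^2)\le64\ell Dp^{-3/2}$ and \eqref{EqLB2} applies. Together, the three bounds give $\tmix\ge cT/(\Delta^3\ell^2)$. \qed

\subsection{The binary tree}
Particles entering an empty subtree drift towards its leaves, and their offspring take a long time to return. We show that this time doubles every $C\sqrt{\log n}$ generations.

\begin{proof}[Proof of Theorem \ref{ThmTree}]
Let the tree have height $H$, with leaves at height $0$. Put
\[
M=2\lceil5\sqrt H\rceil,\quad J=\lfloor H/M\rfloor,\quad N=2^{M/2},\quad\kappa=(2/3)^MN=(4/3)^M/N,\quad\Theta=2^J.
\]
Since $\kappa=(8/9)^{M/2}$, we have $\Theta^3\kappa\to0$ as $H\to\infty$.

A vertex has \emph{level} $j$ if its height is $jM$. It is \emph{visited} from the first time it is occupied. A leaf is \emph{active} once it is visited. A vertex of level $j+1$ is active once $N$ of its descendants of level $j$ are visited. For $1\le j\le J$ put $t_j=2^{j-1}$. Let $q_j$ be the largest probability that a vertex of level $j$ is active by time $t_j$, over initial states with no particle strictly below it. We prove by induction that
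\begin{equation}\label{EqTreeInd}
q_j\le6\Theta^2\kappa .
\end{equation}
For $j=1$, reaching a leaf requires $M$ updates in order along one of $2^M$ paths. So $q_1\le2^M/M!\le\kappa$.

Now let $v$ have level $j+1$, with no particle strictly below it at time $0$. Let $X_t$ and $A_t$ count its descendants of level $j$ that are, respectively, visited and active by time $t$. Put $X_t=0$ for $t\le0$. Nothing strictly below such a descendant is occupied until after its first visit. The strong Markov property at that visit gives
\begin{equation}\label{EqActive}
\E A_t\le\E X_{t-t_j}+q_j\E X_t .
\end{equation}

For $i\ge0$, let $w=(4/3)^i$ at height $jM+i$ and $w=(2/3)^i$ at height $jM-i$. Then $\bar w\le\frac{17}6w$ at all vertices of degree three. Call a strict descendant of $v$ a \emph{source} if it is active and has no other active ancestor strictly below $v$. If $u$ is an inactive descendant of level at most $j$, the sources below $u$ have total weight at most $\kappa w(u)$. This follows by induction on the level: fewer than $N$ of the descendants of $u$ one level down are visited, and each accounts for weight at most $(2/3)^Mw(u)$. So all sources together have weight at most $A_t+\kappa X_t$.

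Let $U_t$ be the set of strict descendants of $v$ that are not at or below a source. Its occupied vertices have degree three. Apply Lemma \ref{LemDrift} with weight $w\one_{U_t}$ and $\alpha=1/140$. As $p\le1/500$, each $x\in\eta_t\cap U_t$ contributes at most $-pw(x)/24$. A particle $x\notin U_t$ contributes only if it is $v$ or a source, and then at most $3pw(x)$. The set $U_t$ only shrinks, which lowers $\Phi_{w\one_{U_t}}(\eta_t)$. This quantity starts at $0$ and stays nonnegative, so
\[
\E\int_0^t\sum_{x\in\eta_r\cap U_r}w(x)\,dr\le72\,t\big[(4/3)^M+\E A_t+\kappa\E X_t\big].
\]

A first visit to level $j$ is a birth next to an occupied parent. That parent lies in $U_r$ and has weight at least $1$. Hence $\E X_t$ is at most $2p$ times the left side. Using $144p\le1$, \eqref{EqActive} and $\Theta(q_j+\kappa)\le1/2$, we obtain
\[
\E X_t\le2\Theta\big[(4/3)^M+\E X_{t-t_j}\big]\qquad(t\le\Theta).
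\]
Two applications give $\E X_{2t_j}\le6\Theta^2(4/3)^M$. Markov's inequality now yields \eqref{EqTreeInd} for $j+1$.

Start from one particle at the root, and fix $v$ of level $J$. With probability $1-o(1)$ it is inactive at time $t_J$. In that case at most a fraction $1/N$ of the leaves below it are occupied. If $p\ge2/N$, this last event has $\pi$-probability $o(1)$, so $\tmix\ge2^{J-1}$. If $p<2/N$, then \eqref{EqLB1} gives $\tmix\ge cN^2$. Both bounds are at least $\exp(c\sqrt{\log n})$.
\end{proof}

\section{Comparison with the random walk}\label{SecWalk}

In this section and the next, $s=s_*$ and $Q=Q_s$. The matrix $Q$ is symmetric, stochastic and positive definite. Let $\sigma$ be an exponential time of mean $s$, independent of the walk, and let $\tau_\eta$ be the hitting time of $\eta$. Define
\[
u_\eta(y)=\P_y(\tau_\eta\le\sigma)=\E_ye^{-\tau_\eta/s},\qquad e_\eta=(I+sL)u_\eta .
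\]
The function $u_\eta$ is increasing and subadditive in $\eta$. The function $e_\eta$ vanishes off $\eta$, and for $y\in\eta$ it equals $1+s\sum_{x\sim y}(1-u_\eta(x))$. Also $u_\eta=Qe_\eta$, so $\|u_\eta\|_1=\|e_\eta\|_1$.

\begin{lemma}[Hitting probabilities]\label{LemPot}
For every $\eta\subset V$:
\begin{enumerate}
\item[(a)] $Q(y,y)e_\eta(y)\ge1-u_{\eta\setminus y}(y)$ for $y\in\eta$;
\item[(b)] $Q\one_\eta\le\|Q\one_\eta\|_\infty\,u_\eta$;
\item[(c)] $Qu_\eta\le2\sqrt{u_\eta}$;
\item[(d)] $\sum_yu_\eta(y)g(y)^2\le s\,\cE_G(g)$ whenever $g$ vanishes on $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\eta\setminus y$ we have $e_\eta\le e_{\eta\setminus y}$. So $1=Qe_\eta(y)\le Q(y,y)e_\eta(y)+u_{\eta\setminus y}(y)$, which is (a). Part (b) is the strong Markov property at $\tau_\eta$. For (c), let $\sigma'$ be an independent copy of $\sigma$. Then
\[
Qu_\eta(y)\le\P_y(\tau_\eta\le\sigma+\sigma')=\E_y\big[(1+\tau_\eta/s)e^{-\tau_\eta/s}\big]\le2\E_ye^{-\tau_\eta/(2s)}\le2\sqrt{u_\eta(y)} .
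\]
For (d), let $w=1-u_\eta$. Off $\eta$ we have $w>0$ and $sLw=u_\eta$. Set $g^2/w=0$ on $\eta$. Each edge satisfies
\[
(g(x)-g(y))^2\ge(w(x)-w(y))\Big(\frac{g(x)^2}{w(x)}-\frac{g(y)^2}{w(y)}\Big).
\]
Summing gives $\cE_G(g)\ge\langle Lw,g^2/w\rangle$, as required.
\end{proof}

For $f\ge0$, let $\nabla f(\eta)$ be the function $y\mapsto f(\eta\cup y)-f(\eta)$ on $V$. It vanishes on $\eta$. With $\nu=f^2\mu$ and $y\notin\eta$, put
\begin{equation}\label{EqDelta}
\delta_y(\eta)=p\mu(\eta)\big(f(\eta\cup y)-f(\eta)\big)^2=\Big(\sqrt{(1-p)\nu(\eta\cup y)}-\sqrt{p\,\nu(\eta)}\Big)^2,
\end{equation}
and define
\[
\cE_0(f)=\sum_\eta\sum_{y\notin\eta}\delta_y(\eta),\qquad R(f)=\sum_\eta\sum_{y\notin\eta}u_\eta(y)\delta_y(\eta).
\]
Thus $\cE_0$ is the Dirichlet form with no constraint. The log-Sobolev inequality for $\mu$ has constant $\log((1-p)/p)/(1-2p)$, read as $2$ at $p=1/2$ \cite{DS}. Therefore
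\begin{equation}\label{EqProdLSI}
\Ent(f^2)\le C\ell\,\cE_0(f).
\end{equation}

\begin{lemma}[Comparison of Dirichlet forms]\label{LemComp}
For every $f\ge0$,
\[
\frac{R(f)}s\le p\sum_\eta\mu(\eta)\,\cE_G(\nabla f(\eta))\le\frac{2\Delta}p\,\cE(f).
\]
\end{lemma}

\begin{proof}
The first inequality is Lemma \ref{LemPot}(d). In the middle sum, edges with one endpoint in $\eta$ contribute at most $\Delta\cE(f)$, and edges with two contribute nothing. For an edge $xy$ disjoint from $\eta$,
\[
(f(\eta\cup x)-f(\eta\cup y))^2\le2(f(\eta\cup x\cup y)-f(\eta\cup x))^2+2(f(\eta\cup x\cup y)-f(\eta\cup y))^2 .
\]
Both differences on the right are legal moves, and $\mu(\eta)=\frac{1-p}p\mu(\eta\cup x)$. So these edges contribute at most $2\Delta\frac{1-p}p\cE(f)$.
\end{proof}

The last lemma of this section shows that smoothing by $Q$ leaves a wide transition zone between the values $0$ and $1$. It is a variant of the fact that $s$ steps of a lazy walk increase a small conductance by a factor $\sqrt s$ \cite{KL}. Put
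\[
B=2+\min\Big\{\frac1{s\gamma},\frac{9\sqrt\Delta}{h\sqrt s}\Big\}.
\]
Every connected graph has $\gamma\ge n^{-2}$, so $B\le2n^2$.

\begin{lemma}[Width of the front]\label{LemFront}
Let $v:V\to[0,1]$, $a=\|v\|_1$, $b=Qv$ and $\Gamma=\sum_xb(x)(1-b(x))$. Then $a(n-a)/n\le B\Gamma$.
\end{lemma}

\begin{proof}
We have $sLb=v-b$, and $(b-\frac12)(v-b)\le b(1-b)$ pointwise. Hence
\[
s\,\cE_G(b)=\langle b-\tfrac12,v-b\rangle\le\Gamma .
\]
Also $a(n-a)/n=\Gamma+\|b-a/n\|_2^2$. The Poincar\'e inequality bounds the last term by $\Gamma/(s\gamma)$.

For the other bound let $\chi=b^2(3-2b)$. Then $|\chi-b|\le b(1-b)$, and
\[
|\chi(x)-\chi(y)|\le6\,|b(x)-b(y)|\,\big[b(x)(1-b(x))+|b(x)-b(y)|\big].
\]
By Cauchy--Schwarz,
\[
\sum_{xy\in E}|\chi(x)-\chi(y)|\le3\sqrt{\Delta\Gamma\cE_G(b)}+6\cE_G(b)\le9\Gamma\sqrt{\Delta/s}.
\]
If $m$ is a median of $\chi$, the co-area formula shows that the left side is at least $h\|\chi-m\|_1$. Thus $\|b-a/n\|_2^2\le\|b-m\|_1\le\Gamma+9\Gamma\sqrt{\Delta/s}/h$.
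\end{proof}

\section{A log-Sobolev inequality with many particles}\label{SecLSI}

Assume in this section that $np\ge3K/2$. By \eqref{EqDefS} and positive definiteness,
\begin{equation}\label{EqFlat}
Q(x,y)\le p/K\qquad\text{for all }x,y .
\end{equation}

\begin{prop}\label{PropLSI}
Inequality \eqref{EqLSI} holds with $T_0=C\Delta^5sB\ell/p$.
\end{prop}

Fix $f\ge0$ with $\mu(f^2)=1$, and write $R=R(f)$. In the rest of this section $\eta$ is a random set with law $\nu=f^2\mu$.

\subsection{Growth of the covered region}
Two-colour a spanning tree of $G$. This gives a partition $V=V_0\cup V_1$ in which every vertex has a neighbour in the other class. Put
\[
A=24\Delta^2,\qquad v_i=\min\{1,Au_{\eta\cap V_i}\},\qquad a_i=\|v_i\|_1\qquad(i=0,1).
\]
We regard $a_i$ as the volume covered by the particles in $V_i$.

\begin{lemma}[Each half covers more than the other]\label{LemHalves}
For $i=0,1$ there is a function $\vartheta_i\ge0$ of $\eta\cap V_i$ such that
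\[
\E[a_{1-i}\mid\eta\cap V_i]\ge a_i+\frac{a_i(n-a_i)}{2Bn}-\vartheta_i,\qquad\E\vartheta_i\le\frac{8A^2R}p+n^{-8}.
\]
\end{lemma}

\begin{proof}
By symmetry take $i=0$.

\emph{A Bernoulli set almost contained in $\eta$.} Given $\eta$, put each $y\in V_1$ in a set $W$ independently with probability $v_0(y)$. Reveal $\eta\cap V_0$ and $W$, and then reveal the states of the vertices of $W$ in a fixed order. For $y\in W$, let $q_y$ be the conditional probability that $y\in\eta$ just before it is revealed. Using fresh independent randomness, couple $\one_{y\in\eta}$ optimally with a variable $\xi_y$ that is Bernoulli$(p/2)$ given the past. Let $\zeta=\{y\in W:\xi_y=1\}$. Given $\eta\cap V_0$, the set $\zeta$ contains each $y\in V_1$ independently with probability $pv_0(y)/2$. Moreover,
\[
\E|\zeta\setminus\eta|=\E\sum_{y\in W}(p/2-q_y)_+ .
\]

The function $\psi(q)=\big(\sqrt{(1-p)q}-\sqrt{p(1-q)}\big)^2$ is convex. For $q\le p/2$ it is at least $(1-q)(\sqrt p-\sqrt q)^2\ge p/16$. Hence $(p/2-q)_+\le8\psi(q)$. Let $\hat q_y=\P(y\in\eta\mid\eta\setminus y)$. For $y\in V_1$, conditioning also on $W$ does not change $\hat q_y$. So $q_y$ is a conditional expectation of $\hat q_y$. Jensen's inequality, the bound $v_0(y)\le Au_{\eta\setminus y}(y)$ and \eqref{EqDelta} give
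\begin{equation}\label{EqMissing}
\E|\zeta\setminus\eta|\le8A\sum_{y\in V_1}\E\big[u_{\eta\setminus y}(y)\,\psi(\hat q_y)\big]\le8AR .
\end{equation}

\emph{The volume covered by $\zeta$.} Condition on $\eta\cap V_0$. Let $b=Qv_0$ and $X=(A/p)Q\one_\zeta$. Any $g\ge0$ with $(I+sL)g\ge0$ satisfies $\sum_{y\sim x}g(y)\le(\Delta+1)g(x)$. This applies to $Q(z,\cdot)$ and to $u_{\eta\cap V_0}$. So $F=Q(z,\cdot)v_0$ satisfies $\sum_{y\sim x}F(y)\le(\Delta+1)^2F(x)$. Every vertex of $V_0$ has a neighbour in $V_1$, and therefore
\[
\sum_{y\in V_1}F(y)\ge\frac{b(z)}{1+(\Delta+1)^2}\ge\frac{b(z)}{3\Delta^2}.
\]
By \eqref{EqFlat}, $X(z)$ is thus a sum of independent variables in $[0,A/K]$, with total mean $m\ge4b(z)$.

If $m\ge2$, the Chernoff bound gives $\P(X(z)<1)\le e^{-K/(4A)}\le n^{-10}$. If $m<2$, then
\[
\E\min\{1,X(z)\}\ge\E\big[X(z)-X(z)^2/4\big]\ge m-\frac{m(m+A/K)}4\ge\frac{3m}8\ge\frac32b(z).
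\]
Since $\min\{1,\frac32b\}\ge b+\frac12b(1-b)$, Lemma \ref{LemFront} yields
\begin{equation}\label{EqGain}
\E\Big[\sum_z\min\{1,X(z)\}\Bigm|\eta\cap V_0\Big]\ge a_0+\frac{a_0(n-a_0)}{2Bn}-n^{-9}.
\end{equation}

\emph{Transfer to $\eta$.} Each $Q\one_\zeta(z)$ has conditional mean at most $p/2$ and summands at most $p/K$. By the Chernoff bound, $\|Q\one_\zeta\|_\infty\le p$ except with conditional probability $ne^{-K/6}$. When this bound holds, Lemma \ref{LemPot}(b) gives $u_{\eta\cap V_1}\ge u_{\zeta\cap\eta}\ge Q\one_{\zeta\cap\eta}/p$, and so
\[
a_1\ge\sum_z\min\{1,X(z)\}-\frac Ap|\zeta\setminus\eta| .
\]
Otherwise this inequality fails by at most $n$. By \eqref{EqMissing} and \eqref{EqGain}, the lemma holds with $\vartheta_0=(A/p)\E[|\zeta\setminus\eta|\mid\eta\cap V_0]+n^{-8}$.
\end{proof}

\subsection{Many particles cover a large region}

\begin{lemma}\label{LemSmall}
For $k\ge1$, let $\mathcal A=\{\eta:\|u_\eta\|_1\le k/(10p)\}$. Then
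\[
\nu(\mathcal A)\le8R/k+2\nu(|\eta|<k).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{LemPot}(a) and \eqref{EqFlat},
\[
|\eta|\le p\|u_\eta\|_1+\sum_{y\in\eta}u_{\eta\setminus y}(y).
\]
By \eqref{EqDelta}, $\nu(\eta\cup y)\le4p\,\nu(\eta)+4\delta_y(\eta)$ for $y\notin\eta$. The set $\mathcal A$ is closed under removing particles. Therefore
\[
\E[|\eta|;\mathcal A]\le5p\,\E[\|u_\eta\|_1;\mathcal A]+4R\le\tfrac k2\,\nu(\mathcal A)+4R .
\]
The left side is at least $k\big(\nu(\mathcal A)-\nu(|\eta|<k)\big)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropLSI}]
We first bound the uncovered volume $Y=2n-a_0-a_1$. Put $\vartheta=\E\vartheta_0+\E\vartheta_1$ and $m=k/(20p)\le n$. Taking expectations in Lemma \ref{LemHalves} and adding the two cases gives
\[
\sum_i\E[a_i(n-a_i)]\le2Bn\vartheta,\qquad\text{hence}\qquad\sum_i\E[n-a_i;\,a_i\ge m]\le\frac{2Bn\vartheta}m .
\]
The event $\{a_i\ge m\}$ depends only on $\eta\cap V_i$, so the same lemma gives
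\[
\E[n-a_{1-i};\,a_i\ge m]\le\E[n-a_i;\,a_i\ge m]+\E\vartheta_i .
\]
Since $u_\eta\le v_0+v_1$, outside $\mathcal A$ at least one $a_i$ is at least $m$. Thus $\E Y\le5Bn\vartheta/m+2n\nu(\mathcal A)$. By Lemmas \ref{LemHalves} and \ref{LemSmall} and the bound $B\le2n^2$,
\begin{equation}\label{EqVoid}
p\,\E Y\le CA^2B\frac{np}kR+4n\,\nu(|\eta|<k)+Cn^{-5}.
\end{equation}

Next we bound $\cE_0(f)$. Let $\varepsilon=(4A)^{-2}$. The terms $\delta_y(\eta)$ with $u_\eta(y)\ge\varepsilon$ sum to at most $R/\varepsilon$. For the others use $\delta_y(\eta)\le p\,\nu(\eta)+\nu(\eta\cup y)$. This gives
\[
\cE_0(f)\le16A^2R+p\,\E|\{y:u_\eta(y)<\varepsilon\}|+\E|\mathcal J|,\qquad\mathcal J=\{y\in\eta:u_{\eta\setminus y}(y)<\varepsilon\}.
\]
If $u_\eta(y)<\varepsilon$ then $v_0(y)\le1/2$, so there are at most $2Y$ such vertices.

Now let $y\in\mathcal J\cap V_1$. Then $u_{\eta\cap V_0}(y)<\varepsilon$, so Lemma \ref{LemPot}(c) gives $Qv_0(y)\le2A\sqrt\varepsilon=1/2$. Also $e_\eta(y)\ge(1-\varepsilon)K/p\ge1/p$ by Lemma \ref{LemPot}(a). Hence
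\[
n-a_0\ge\langle u_\eta,1-v_0\rangle=\langle e_\eta,1-Qv_0\rangle\ge\frac{|\mathcal J\cap V_1|}{2p}.
\]
The same holds with the classes exchanged, so $|\mathcal J|\le2pY$. We conclude that
\[
\cE_0(f)\le16A^2R+4p\,\E Y .
\]
Combining this with \eqref{EqProdLSI}, \eqref{EqVoid} and Lemma \ref{LemComp} gives
\[
\Ent(f^2)\le C\frac{np}k\cdot\frac{\Delta^5sB\ell}p\,\cE(f)+Cn\ell\,\nu(|\eta|<k)+C\ell n^{-5}.
\]
This implies \eqref{EqLSI} for large $n$.
\end{proof}

\section{Proofs of Theorems \ref{ThmTrans} and \ref{ThmGen}}\label{SecProof}

Let $0=\lambda_1<\lambda_2\le\dots\le\lambda_n$ be the eigenvalues of $L$, with orthonormal eigenfunctions $\phi_i$. Then
\begin{equation}\label{EqSpec}
Q_s(x,x)-\frac1n=\sum_{i\ge2}\frac{\phi_i(x)^2}{1+s\lambda_i}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmGen}]
Write $s=s_*$. If $np\ge3K/2$, Proposition \ref{PropLSI} and Lemma \ref{LemMix} give $\tmix\le C\Delta^5sB\ell^3/p$. The claim follows from the definition of $B$.

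If $np<3K/2$, an ordinary log-Sobolev inequality suffices, as in \cite{HMT}. In this case \eqref{EqSpec} is at most $1/(2n)$. Summing over $x$ gives $s\gamma\ge1$, so $1/\lambda_i\le2s/(1+s\lambda_i)$ for $i\ge2$. By Cauchy--Schwarz, a function $g$ on $V$ with mean $m$ satisfies
\[
(g(x)-m)^2\le\cE_G(g)\sum_{i\ge2}\frac{\phi_i(x)^2}{\lambda_i}\le\frac sn\,\cE_G(g).
\]
Consequently $\|g\|_2^2=\|g-m\|_2^2+nm^2\le2s\,\cE_G(g)$ if $g$ vanishes somewhere or has mean zero.

Given $f\ge0$ on nonempty sets, define $f(\emptyset)=\frac1n\sum_xf(\{x\})$. The last inequality then applies to $\nabla f(\eta)$ for every $\eta$. Lemma \ref{LemComp} and \eqref{EqProdLSI} give $\Ent(f^2)\le T_1\cE(f)$, with $T_1=C\Delta s\ell/p$. Passing from $\mu$ to $\pi$ multiplies the Dirichlet form by $1/\mu(\eta\ne\emptyset)$, and the entropy by at most this factor. So the same inequality holds for $\pi$. The bound $\tmix\le CT_1\log\log(1/\min\pi)$ from \cite{DS}, with $\min\pi\ge n^{-n}$, gives $\tmix\le C\Delta s\ell^2/p$.
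\end{proof}

\begin{proof}[Proof of Corollary \ref{CorExp}]
Let $g=Q_s(x,\cdot)$ and $a=g(x)-1/n>0$. Then $s\cE_G(g)=g(x)-\|g\|_2^2\le a$. The set $\{g>1/n+a/2\}$ is a proper subset of $V$ with at most $2/a$ elements. So $g$ drops by at least $a/2$ along a path of length at most $2/a$, and $\cE_G(g)\ge a^3/8$. Hence $a\le\sqrt{8/s}$ and $s_*\le72(K/p)^2$ on every graph. Theorem \ref{ThmGen} now gives (1).

By \eqref{EqSpec} we also have $s_*\le1+3K/(p\gamma)$. Together with Theorem \ref{ThmGen} and \eqref{EqLB1}, this gives (2).
\end{proof}

Now let $G$ be transitive, and let $\beta(r)$ be the volume of a ball of radius $r$. We use the case $d=1$ of a result of Tessera and Tointon \cite[Corollary 1.5]{TT}. It provides an absolute constant $C_1$ with the following property: if $r\ge C_1$ and $\beta(r)\le r^2/C_1$, then $\beta(r')\le C_1(r'/r)\beta(r)$ for all $r'\ge r$. Taking $r'=D$, we obtain for all integers $0\le r\le D$
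\begin{equation}\label{EqVolume}
\beta(r)\ge c\min\big\{(r+1)^2,\ (r+1)n/D\big\}.
\end{equation}

\begin{lemma}[Random walk on transitive graphs]\label{LemTransWalk}
If $G$ is transitive, then $h\ge1/(2D)$, and for $s\ge1$
\[
Q_s(x,x)-\frac1n\le C\Big(\frac\ell s+\frac D{n\sqrt s}\Big).
\]
\end{lemma}

\begin{proof}
We use the classical averaging over geodesics; compare \cite{CS}. From each vertex $x$, run a uniform geodesic to a uniform point of the ball of radius $r$ around $x$. By transitivity, the expected number of steps leaving a vertex is the same for all vertices, so it is at most $r$. Each edge is therefore crossed at most $2r$ times in expectation. If $M_r$ denotes averaging over balls of radius $r$, Cauchy--Schwarz gives
\[
\|g-M_rg\|_2^2\le2r^2\cE_G(g).
\]
The case $r=D$ gives $\gamma\ge1/(2D^2)$. Counting crossings of $\partial S$ in that case gives $2|S|(n-|S|)/n\le2D|\partial S|$, so $h\ge1/(2D)$.

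Let $N(\lambda)=|\{i\ge2:\lambda_i\le\lambda\}|$. For $\lambda\ge1/(2D^2)$ take $r=\lfloor(8\lambda)^{-1/2}\rfloor\le D$. Each eigenfunction counted by $N(\lambda)$ has $\|M_r\phi_i\|_2\ge1/2$. The squared Hilbert--Schmidt norm of $M_r$ is $n/\beta(r)$. By \eqref{EqVolume},
\[
\frac{N(\lambda)}n\le\frac4{\beta(r)}\le C\Big(\lambda+\frac{D\sqrt\lambda}n\Big).
\]
By transitivity, \eqref{EqSpec} equals its average over $x$, which is
\[
\int_{1/(2D^2)}^\infty\frac{N(\lambda)}n\,\frac{s\,d\lambda}{(1+s\lambda)^2}.
\]
Use the bound above for $\lambda\le1$, and $N(\lambda)\le n$ for $\lambda>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTrans}]
The lower bound was proved in Section \ref{SecLower}. By Lemma \ref{LemTransWalk},
\[
s_*\le C\Delta^4\ell^2\Big(\frac1p+\frac{D^2}{n^2p^2}\Big),\qquad\frac{\sqrt{s_*}}h\le C\Delta^2\ell\Big(\frac D{\sqrt p}+\frac{D^2}{np}\Big).
\]
Since $np\ge1$, the sum of these is at most $C\Delta^4\ell^2pT$. Theorem \ref{ThmGen} gives $\tmix\le C\Delta^{10}\ell^5T$.
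\end{proof}

\section{Conclusion and open questions}\label{SecConc}

The upper bounds use only reversibility, a lower bound on the Dirichlet form, and the fact that the empty set is never reached. They therefore also hold for the biased annihilating branching process, in which $c_x$ is the number of occupied neighbours of $x$.

Our results are sharp only up to logarithmic factors, and we have not optimised the exponents. Some logarithms are necessary: on the two-dimensional torus at $p=c/n$, the mixing time exceeds $T$ by a factor of at least $c\log n$ \cite{Sh}. At fixed density we expect $\tmix$ to be of order exactly $D$ on transitive graphs of bounded degree, and of order $\log n$ on expanders.

For general graphs, Theorem \ref{ThmTree} shows that the diameter and the relaxation time do not bound $\tmix$ up to polylogarithmic factors. We have no matching upper bound on the tree. It is natural to ask whether the tree is the worst case, that is, whether $\tmix\le D\exp(C\sqrt{\log n})$ on every graph, with $C$ depending only on $p$ and $\Delta$.

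\end{document}
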